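\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CR}{\mathcal R}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\jz}{\langle z\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hyperbolic-hyperbolic systems: large data]{Large data for the hyperbolic-hyperbolic Davey--Stewartson and spin-field systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local existence theory for the hyperbolic-hyperbolic Davey--Stewartson system in Sobolev spaces, begun by Linares and Ponce, requires small data. We determine exactly when this requirement can be dropped. For one sign of the coupling the system is locally well posed for all data in weighted Sobolev spaces. For the other sign it is locally solvable near a datum if and only if a spectral condition holds on every characteristic line, and there are compactly supported data of arbitrarily high finite regularity which have no solution of that regularity. The criterion comes from an ODE for equivariant modes along the characteristics. The same method gives large data local solutions of the Hamiltonian hyperbolic-hyperbolic spin-field system.
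\end{abstract}
\maketitle

\section{Introduction}\label{In}

This paper is concerned with the Cauchy problem, for data of any size, for the hyperbolic-hyperbolic Davey--Stewartson system
\begin{equation}\label{DS0}
\left\{\begin{aligned}
&iu_t+\square u=c_1|u|^2u+c_2u\phi_X,\\
&\square\phi=(|u|^2)_X,
\end{aligned}\right.
\end{equation}
where $\square=\p_X^2-\p_Y^2$, $u$ is complex, $\phi$ is real, $c_1\in\R$ and $c_2\in\R\setminus\{0\}$. In the characteristic coordinates $x=\frac12(X+Y)$, $y=\frac12(X-Y)$ one has $\square=\p_x\p_y$. We impose the usual radiation condition that $\phi\to0$ as $x\to-\infty$ and as $y\to-\infty$, and write $\p_x^{-1}=\int_{-\infty}^x$, $\p_y^{-1}=\int_{-\infty}^y$. After multiplying $u$ by $\sqrt{|c_2|/8}$, the system becomes
\begin{equation}\label{DS}
iu_t+u_{xy}+V(u)u=0,\qquad V(u)=\chi|u|^2+2\sigma\big(\p_y^{-1}\p_x+\p_x^{-1}\p_y\big)|u|^2,
\end{equation}
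with $\chi\in\R$ and $\sigma=-\operatorname{sgn}c_2$.

\smallskip

Davey--Stewartson systems describe a wave packet coupled to the mean field that it generates \cite{DS}. Ghidaglia and Saut \cite{GS} sorted them into four classes according to the types of the two operators, and solved the local Cauchy problem when the field equation is elliptic. When it is hyperbolic the nonlinearity loses a derivative, as one sees in \eqref{DS}. Linares and Ponce \cite{LP} recovered this derivative through the smoothing effect of the linear flow. They proved local well-posedness for \emph{small} data in weighted Sobolev spaces, for \eqref{DS0} and for the elliptic-hyperbolic system. Further small data results are in \cite{H1,Ch}, and in \cite{KPV1} for the wider class of Zakharov--Schulman systems. Hayashi and Saut \cite{HS1} treated analytic data.

For the elliptic-hyperbolic system, smallness was removed by Hayashi \cite{H2}. For the related Ishimori system see the small data results \cite{HS1,HS2} and the large data elliptic-hyperbolic result of Kenig, Ponce and Vega \cite{KPV2}. For \eqref{DS0}, as far as we know, it has remained open whether large Sobolev data have solutions even for a short time. We show that the answer depends on $\sigma$, and we find the exact region of local solvability.

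Our reduction resembles the one used by Lu, Nahmod and Zeng \cite{LNZ} for the hyperbolic-hyperbolic spin-field system of Martina \emph{et al.} \cite{Martina}. They impose equivariance under a two-parameter group adapted to the characteristics, and integrate the field equation. What remains is an ODE in one variable, whose relevant solutions are selected by an invariant manifold at one end and controlled by conserved or monotone quantities. In \cite{LNZ} this yields nonlinear standing waves, equivariant under time translations and hyperbolic rotations. We study equivariant modes of the linear equation satisfied by the highest derivatives of an arbitrary solution, using translations in time and in one characteristic direction. The resulting ODE lives on the other characteristic. It reduces to the Zakharov--Shabat system
\begin{equation}\label{ZS}
\psi'=\begin{pmatrix}-i\la/2&q\\-\sigma\bar q&i\la/2\end{pmatrix}\psi,
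\end{equation}
where $q$ is a \emph{slice} of $u$, meaning one of the functions $u(x,\cdot)$ or $u(\cdot,y)$. Real values of $\la$ give waves which are simply transported, while a nonreal eigenvalue gives an elliptic equation hidden inside \eqref{DS}.

For an integer $s\ge0$ and $z=(x,y)$, let $\Sigma^s=\{u\in H^s(\R^2):\jz^su\in L^2\}$. For $q\in L^1(\R)$ and $\Im\la\ge0$, let $a(\la;q)$ be the Wronskian of the Jost solutions of \eqref{ZS}, defined in Section \ref{S:modes}. We call $u\in\Sigma^4$ \emph{stable} if $a(\la;q)\neq0$ for every slice $q$ of $u$ and all $\Im\la\ge0$. We also put
\[
\mathcal L(u)=\sup\{\|q\|_{L^1(\R)}: q\text{ is a slice of }u\},
\]
which is invariant under the scaling of \eqref{DS}. Our results can be summarized as follows.

\begin{mthm}
Let $s\ge4$ be an integer and $\chi\in\R$. A datum $u_0\in\Sigma^s$ has a neighborhood in $\Sigma^s$ whose elements all admit a local $H^s$ solution of \eqref{DS} if and only if $u_0$ is stable. On the open set of stable data, \eqref{DS} is locally well posed in $\Sigma^s$ with a locally Lipschitz flow.

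If $\sigma=-1$, all data are stable. If $\sigma=1$, all data with $\mathcal L(u_0)<\frac\pi2$ are stable, while for every $\ep>0$ there is a compactly supported $u_0$ with
\[
\|u_0\|_{H^s}<\ep,\qquad\mathcal L(u_0)<\tfrac\pi2+\ep,
\]
which has no solution in $L^\infty([0,T];H^s)$ for any $T>0$.

The spin-field system of \cite{Martina,LNZ}, written in a stereographic coordinate, has a unique local solution for every datum in $\Sigma^s$, $s\geq6$, for both targets $\mathbb S^2$ and $\mathbb H^2$.
\end{mthm}

Precise statements open Sections \ref{S:WP}, \ref{S:NE} and \ref{S:spin}. Three comments are in order. First, for $\sigma=1$ the theorem of \cite{LP} fails without smallness, and smallness in an unweighted Sobolev norm is not enough. Second, the data without solutions have finite, though arbitrarily high, regularity; we make no such claim for $C^\infty$ data. Third, the mechanism uses that the two equations in \eqref{DS0} have the same characteristics. We do not discuss other choices of the two operators.

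The argument does not rely on integrability of \eqref{DS}, but it borrows from integrable systems. The operator $\CR_q$ below is the recursion operator of \cite{AKNS}. If $\chi=0$ and one of the two field terms is deleted, \eqref{DS} becomes the integrable equation of Calogero--Degasperis and Zakharov \cite{CD,Z}, whose eigenvalues are known to obey a Burgers equation \cite{Bo}. The completeness relation in Proposition \ref{P:W} goes back to Kaup \cite{Kaup}, and the constant $\frac\pi2$ for \eqref{ZS} is due to Klaus and Shaw \cite{KS}. We prove both in the form needed. Deducing nonexistence from the regularity that an elliptic mode forces on the datum follows the pattern of \cite{Me,LMX}.

Section \ref{S:sol} isolates the principal part of \eqref{DS}, and Section \ref{S:modes} studies its equivariant modes. Well-posedness is proved in Section \ref{S:WP} and nonexistence in Section \ref{S:NE}. Section \ref{S:spin} treats the spin-field system. The Appendix contains the parabolic approximation used to construct solutions.

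\section{Solutions and the principal part}\label{S:sol}

We write $\|\cdot\|$ for $L^2$ norms and $\langle f,g\rangle=\Re\int f\bar g$. Operators and multilinear maps are only assumed to be linear over $\R$. The norm
\[
\|u\|_{\Sigma^s}=\|\p_x^su\|+\|\p_y^su\|+\|\jz^su\|
\]
controls $\|z^\alpha\p^\beta u\|$ for $|\alpha|+|\beta|\le s$, and $\Sigma^s$ embeds compactly in $\Sigma^{s-1}$. The one-dimensional Sobolev inequality gives
\begin{equation}\label{trace}
\|u\|_{L^\infty_xL^2_y}\le C\|u\|_{H^1},\qquad\|u\|_{L^\infty_xL^1_y}\le C\|u\|_{\Sigma^2}.
\end{equation}
By density, for $u\in\Sigma^2$ the map $x\mapsto u(x,\cdot)\in L^1$ is continuous and tends to $0$ at infinity. Equation \eqref{DS} is symmetric in $x$ and $y$, so each statement about the slices $u(x,\cdot)$ has a mirror image, which we use freely.

\medskip
\noindent{\bf Solutions.} By \eqref{trace}, $V$ is a bounded quadratic map from $H^2$ to $L^\infty$. For $s\ge4$, an \emph{$H^s$ solution} on $[0,T]$ is a function $u\in L^\infty([0,T];H^s)$ satisfying \eqref{DS} in distributions. By the next lemma such a $u$ is Lipschitz in $t$ with values in $H^{s-2}$, so $u(t)\in H^s$ is defined for every $t$. If $u\in L^\infty([0,T];\Sigma^s)$, it is Lipschitz with values in $\Sigma^{s-2}$.

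\medskip
\noindent{\bf The principal part.} For $q\in L^2(\R)$ define, on functions of $y$,
\begin{equation}\label{R}
\CR_qv=iv_y+\CB_qv,\qquad\CB_qv=4i\sigma q\,\p_y^{-1}\Re(\bar qv).
\end{equation}
The map $q\mapsto\CB_q$ is a bounded quadratic map from $L^2(\R)$ to the bounded operators on $L^2(\R)$. If $q$ also depends on $(t,x)$, these operators act for each fixed $(t,x)$.

\begin{lemma}\label{L:top}
For $s\ge2$ and $u\in H^s$,
\begin{equation}\label{top}
\p_x^s\big(iV(u)u\big)=\p_x\big(\CB_u\p_x^su\big)+f_s(u),
\end{equation}
where $f_s$ is the restriction to the diagonal of a bounded trilinear map $(H^s)^3\to L^2$. For $s\ge4$ one has $\|f_s(u)\|\le C\|u\|_{H^{s-1}}^2\|u\|_{H^s}$.
\end{lemma}

\begin{proof}
By density we may take $u$ in the Schwartz class. Expand both sides by the Leibniz rule. The terms containing $\p_x^{s+1}u$ cancel, and three kinds of terms remain.

Local cubic terms carry $s$ derivatives in all. The Gagliardo--Nirenberg inequalities bound them by $C\|u\|_{L^\infty}^2\|u\|_{H^s}$. The term $\p_x^su\cdot\p_x^{-1}\p_y|u|^2$ is bounded by $C\|u\|_{H^s}\|u\|_{H^2}^2$. The other terms have the form
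\[
\p_x^{j_1}u\;\p_y^{-1}\big(\p_x^{j_2}u\,\p_x^{j_3}\bar u\big),\qquad j_1+j_2+j_3=s+1,\quad j_1,j_2,j_3\le s.
\]
For fixed $x$ the $L^2_y$ norm of such a term is at most the product of the $L^2_y$ norms of its three factors. We put the factor of highest order in $L^2_x$ and the other two in $L^\infty_x$. By \eqref{trace} these two cost $\lfloor\frac{s+1}2\rfloor+1$ derivatives at most. This number is $\le s$ for $s\ge2$ and $\le s-1$ for $s\ge4$. The same bounds apply to three different functions.
\end{proof}

Thus, if $u$ is an $H^s$ solution, $v=\p_x^su$ satisfies
\begin{equation}\label{veq}
v_t=\p_x(\CR_uv)+f_s(u),\qquad f_s(u)\in L^\infty([0,T];L^2).
\end{equation}

\section{Equivariant modes along characteristics}\label{S:modes}

Freeze the coefficient in \eqref{veq} at a slice $q(y)$. The equation $v_t=\p_x\CR_qv$ is then invariant under translations in $(t,x)$. We look for equivariant solutions $e^{i\xi(x+\la t)}\ell$ of its adjoint, where
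\[
\ell(v)=\int_\R(A_1v+A_2\bar v)\,dy.
\]
This asks that $\ell\,\CR_q=\la\ell$. Introducing a field $A_0$ with $A_0(+\infty)=0$, one is led to
\begin{equation}\label{ODE}
A_1'=i\la A_1-2\sigma\bar qA_0,\qquad A_2'=-i\la A_2+2\sigma qA_0,\qquad A_0'=qA_1-\bar qA_2.
\end{equation}
This system conserves $A_0^2-\sigma A_1A_2$. On the zero level it is solved by
\begin{equation}\label{squares}
(A_1,A_2,A_0)=(\psi_2^2,\ \sigma\psi_1^2,\ \psi_1\psi_2),
\end{equation}
where $\psi$ is any solution of \eqref{ZS}.

\begin{lemma}\label{L:adjoint}
Let $q\in L^1\cap L^2$, and let $\psi$ be a bounded solution of \eqref{ZS} with $\psi_1\psi_2\to0$ at $+\infty$. Then the functional given by \eqref{squares} satisfies $\ell(\CR_qv)=\la\ell(v)$ for $v\in C_c^\infty(\R)$.
\end{lemma}

\begin{proof}
The function $\Phi=\p_y^{-1}\Re(\bar qv)$ is real and vanishes at $-\infty$, while $A_0$ vanishes at $+\infty$. By \eqref{ODE},
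\begin{align*}
\ell(\CB_qv)&=4i\sigma\int A_0'\Phi=-2i\sigma\int A_0(\bar qv+q\bar v),\\
\ell(iv_y)&=\int(-iA_1'v+iA_2'\bar v)=\la\ell(v)+2i\sigma\int A_0(\bar qv+q\bar v).\qedhere
\end{align*}
\end{proof}

\noindent{\bf Solutions selected at the two ends.} For $q\in L^1$ and $\Im\la\ge0$, the letters $\psi$ and $\varphi$ now denote the Jost solutions $\psi=e^{i\la y/2}m$ and $\varphi=e^{-i\la y/2}\mu$ of \eqref{ZS}, where
\begin{equation}\label{Volt}
\begin{aligned}
m_1&=-\int_y^\infty e^{i\la(y'-y)}qm_2\,dy',& m_2&=1+\sigma\int_y^\infty\bar qm_1\,dy',\\
\mu_2&=-\sigma\int_{-\infty}^ye^{i\la(y-y')}\bar q\mu_1\,dy',\qquad&\mu_1&=1+\int_{-\infty}^yq\mu_2\,dy'.
\end{aligned}
\end{equation}
For $\Im\la>0$ they span the stable manifold at $+\infty$ and the unstable manifold at $-\infty$. Their Wronskian is independent of $y$:
\[
a(\la;q)=\varphi_1\psi_2-\varphi_2\psi_1=m_2(-\infty)=\mu_1(+\infty).
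\]
We call a map between Banach spaces \emph{regular} if it is smooth and each of its derivatives, including the map itself, is bounded on bounded sets.

\begin{lemma}\label{L:Jost}
The maps $q\mapsto m,\mu$ are regular from $L^1$ to the bounded continuous functions of $(y,\la)\in\R\times\{\Im\la\ge0\}$, and $m,\mu$ are holomorphic in $\Im\la>0$. The maps
\[
q\mapsto\la m_1,\quad\la(m_2-1),\quad\la(\mu_1-1),\quad\la\mu_2
\]
are regular from $W^{1,1}(\R)$ to the same space. The corresponding statements hold for $a$ and $\la(a-1)$.
\end{lemma}

\begin{proof}
Iterate \eqref{Volt}. The $n$-th term is an integral over a simplex of $n$ factors $q$ or $\bar q$, times an exponential of modulus at most $1$. Its $j$-th derivative in $q$ has norm at most $\|q\|_{L^1}^{n-j}/(n-j)!$. This gives the first statement. For $q\in W^{1,1}$, integration by parts gives
\[
i\la m_1=qm_2+\int_y^\infty e^{i\la(y'-y)}\big(q'm_2-\sigma|q|^2m_1\big)\,dy'.
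\]
So $\la m_1$ is regular, and by \eqref{Volt} so is $\la(m_2-1)$. The proof for $\mu$ is the same.
\end{proof}

\begin{lemma}\label{L:zeros}
Let $q\in W^{1,1}(\R)$.
\begin{enumerate}
\item If $\sigma=-1$, then $|a|\ge1$ on $\Im\la\ge0$.
\item If $\sigma=1$ and $\|q\|_{L^1}<\frac\pi2$, then $a\ne0$ on $\Im\la\ge0$.
\item If $\sigma=1$, $q\ge0$ and $\frac\pi2<\|q\|_{L^1}<\frac{3\pi}2$, then $a$ has a zero with $\Im\la>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $m_1'=-i\la m_1+qm_2$ and $m_2'=-\sigma\bar qm_1$, hence
\[
\big(|m_2|^2+\sigma|m_1|^2\big)'=2\sigma\Im\la\,|m_1|^2.
\]
For $\sigma=-1$ the quantity $|m_2|^2-|m_1|^2$ is nonincreasing and equals $1$ at $+\infty$. So $|m_2|\ge1$.

(2) On the largest interval $(y_0,\infty)$ where $m_2\ne0$, the ratio $r=m_1/m_2$ solves $r'=-i\la r+q+\bar qr^2$. Thus $|r|'\ge-|q|(1+|r|^2)$ a.e. Since $r(+\infty)=0$, we get $|r|\le\tan\|q\|_{L^1}$. Then $m_2=\exp\int_y^\infty\bar qr$ is bounded away from zero, so $y_0=-\infty$ and $a\neq0$.

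(3) At $\la=0$ one has $m_2=\cos\int_y^\infty q$, so $a(0)<0$. On the positive imaginary axis $a$ is real by \eqref{Volt}, and it tends to $1$ by Lemma \ref{L:Jost}.
\end{proof}

For $u\in\Sigma^4$ set
\[
\delta(u)=\inf\{|a(\la;q)|:\ \Im\la\ge0,\ q\text{ is a slice of }u\}.
\]
By \eqref{trace} the slices of $u$ are bounded in $W^{1,1}$, so $a\to1$ uniformly as $|\la|\to\infty$. Together with $0$ they form a compact subset of $L^1$. Hence \emph{$u$ is stable if and only if $\delta(u)>0$}. By Lemma \ref{L:Jost}, $\delta$ is Lipschitz for the $\Sigma^2$ norm on $\Sigma^2$-bounded sets. In particular the stable set is open.

\section{Well-posedness for stable data}\label{S:WP}

\begin{mainthm}\label{M1}
Let $\sigma=\pm1$, $\chi\in\R$ and $R_0,\delta_0>0$. There is $T>0$ with the following property. For every integer $s\ge4$ and every $u_0\in\Sigma^s$ with $\|u_0\|_{\Sigma^4}\le R_0$ and $\delta(u_0)\ge\delta_0$, equation \eqref{DS} has a solution $u\in C([-T,T];\Sigma^s)$ with $u(0)=u_0$. It is unique in $L^\infty([-T,T];\Sigma^s)$, and $u_0\mapsto u$ is Lipschitz on $\Sigma^s$-bounded sets of such data.
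\end{mainthm}

For $\sigma=-1$ one may take $\delta_0=1$ by Lemma \ref{L:zeros}, so there is no restriction on the data. The proof uses the modes with real $\la$ to turn \eqref{veq} into a transport equation with constant coefficients.

\subsection{Preliminaries}
For $q\in L^1$, $v\in L^1\cap L^2$ and $\la\in\R$ let
\[
(W_qv)(\la)=\int_\R\big(\psi_2^2v+\sigma\psi_1^2\bar v\big)\,dy.
\]
Thus $W_0v=\int e^{i\la y}v\,dy$ is the Fourier transform.

\begin{prop}\label{P:W}
\begin{enumerate}
\item The map $q\mapsto W_q$ is regular from $L^1$ to the bounded operators on $L^2(\R)$. So is the map $q\mapsto\la(W_q-W_0)$ from $W^{1,1}$.
\item If $q\in W^{1,1}$ and $v\in H^1(\R)$, then $W_q\CR_qv=\la W_qv$.
\item If $q\in W^{1,1}$ and $|a|\ge\delta>0$ on $\Im\la\ge0$, then $\|v\|\le C\delta^{-2}\|W_qv\|$, where $C$ depends only on a bound for $\|q\|_{L^1}$.
\end{enumerate}
\end{prop}

\begin{proof}
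(1) Differentiating $m_2^2$ and $e^{2i\la y}m_1^2$ gives
\[
\psi_2^2=e^{i\la y}\Big(1+2\sigma\int_y^\infty\bar qm_1m_2\,d\eta\Big),\qquad
\psi_1^2=-2e^{-i\la y}\int_y^\infty e^{2i\la\eta}qm_1m_2\,d\eta.
\]
Let $\mathcal F_\eta v=W_0(\mathbf 1_{y<\eta}v)$, so that $\|\mathcal F_\eta v\|\le\sqrt{2\pi}\|v\|$. By Fubini's theorem,
\[
W_qv=W_0v+2\sigma\int_\R(m_1m_2)(\eta,\la)\Big(\bar q(\eta)\,\mathcal F_\eta v-e^{2i\la\eta}q(\eta)\,\overline{\mathcal F_\eta v}\Big)\,d\eta.
\]
Now (1) follows from Minkowski's inequality and Lemma \ref{L:Jost}. The same argument at $-\infty$ shows that the maps $w\mapsto\int\varphi_j^2w\,dy$ are bounded on $L^2$, with norms depending only on a bound for $\|q\|_{L^1}$.

(2) This follows from Lemma \ref{L:adjoint} by density.

(3) We claim that for $v,w\in C_c^\infty(\R)$,
\begin{equation}\label{complete}
2\pi\int wv\,dy=\int_\R\bigg(\frac{W_qv}{a^2}\int\varphi_1^2w\,dy-\sigma\,\overline{\frac{W_qv}{a^2}\int\varphi_2^2\bar w\,dy}\bigg)\,d\la.
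\end{equation}
Taking $w=\bar v$ and using the bounds just obtained then gives (3).

Put $P_{jk}=\varphi_j(y)\psi_k(y')/a$ and $Q_{jk}=\psi_j(y)\varphi_k(y')/a$. The integrand in \eqref{complete} equals
\begin{equation}\label{kernel}
\iint w(y)\Big(\big(P_{12}^2-\overline{P_{21}^2}\big)v(y')+\sigma\big(P_{11}^2-\overline{P_{22}^2}\big)\bar v(y')\Big)\,dy\,dy'.
\end{equation}
As a function of $y$, the matrix $T=P-Q$ solves \eqref{ZS} and equals $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ at $y=y'$. For real $\la$ the map $(f_1,f_2)\mapsto(\bar f_2,-\sigma\bar f_1)$ preserves solutions. Hence $T_{12}^2=\overline{T_{21}^2}$ and $T_{11}^2=\overline{T_{22}^2}$. So in \eqref{kernel} we may replace $P_{jk}^2$ by
\[
G_{jk}=\begin{cases}P_{jk}^2,&y<y',\\ P_{jk}^2-T_{jk}^2=2P_{jk}Q_{jk}-Q_{jk}^2,&y>y'.\end{cases}
\]
Since $a$ has no zeros, $G_{jk}$ is holomorphic in $\Im\la>0$ and continuous up to the real axis. We have
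\begin{gather*}
a^2P_{jk}^2=e^{i\la(y'-y)}\mu_j^2(y)m_k^2(y'),\qquad a^2Q_{jk}^2=e^{i\la(y-y')}m_j^2(y)\mu_k^2(y'),\\
a^2P_{jk}Q_{jk}=(\mu_jm_j)(y)\,(\mu_km_k)(y').
\end{gather*}
With $\rho=|y-y'|$, Lemma \ref{L:Jost} therefore gives
\[
G_{jk}=c_{jk}e^{i\la\rho}+H_{jk},\qquad|H_{jk}|\le C\big(\langle\la\rangle^{-1}e^{-\rho\Im\la}+\langle\la\rangle^{-2}\big),
\]
where $c_{12}=\mathbf 1_{y<y'}$, $c_{21}=-\mathbf 1_{y>y'}$ and $c_{11}=c_{22}=0$. By Cauchy's theorem on a half disc,
\[
\Big|\int_{-R}^RH_{jk}\,d\la\Big|\le C\int_0^\pi e^{-\rho R\sin\theta}\,d\theta+\frac CR.
\]
This tends to zero boundedly for $y\ne y'$, so the $H_{jk}$ contribute nothing to \eqref{complete}. The remaining terms turn \eqref{kernel} into $\iint e^{i\la(y'-y)}w(y)v(y')\,dy\,dy'$, whose integral in $\la$ is $2\pi\int wv$.
\end{proof}

\subsection{The linear equation}
We allow a real drift $d$, which is needed in Section \ref{S:spin}. Assume that $q(t,x,y)$ and $d(t,x,y)\in\R$ satisfy
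\begin{equation}\label{coef}
\|(q,q_x,q_y,q_{xy},q_t)\|_{L^\infty_{t,x}L^1_y}+\|(d,d_y)\|_{L^\infty}\le K.
\end{equation}
Write $W=W_{q(t,x,\cdot)}$. By Proposition \ref{P:W}(1) and the chain rule, the operators $W$, $\p_xW$ and
\[
M=\p_tW-\la\,\p_xW+W\,(\p_x\CB_q)
\]
are bounded from $L^2_{x,y}$ to $L^2_{x,\la}$, with norms at most $C(K)$.

\begin{lemma}\label{L:linear}
Let $v\in L^\infty_tH^2$ and $v_t\in L^\infty_tL^2$. Then
\begin{equation}\label{conj}
(\p_t-\la\p_x)Wv=W\big(v_t-\p_x(\CR_qv)\big)+Mv.
\end{equation}
Suppose also that $|a(\la;q(t,x,\cdot))|\ge\delta>0$ for all $t,x$ and $\Im\la\ge0$, and that
\begin{equation}\label{lin}
v_t=\p_x(\CR_qv)+d\,v_y+\ep\Delta v+f,\qquad0\le\ep\le1.
\end{equation}
Then, with positive constants depending only on $K$ and $\delta$,
\begin{equation}\label{energy}
\frac d{dt}\|Wv\|^2+c\,\ep\|\nabla v\|^2\le C\|v\|\big(\|v\|+\|f\|\big).
\end{equation}
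\end{lemma}

\begin{proof}
By Proposition \ref{P:W}(2), $W\CR_qv_x=\la\p_x(Wv)-\la(\p_xW)v$. This gives \eqref{conj}. Pair \eqref{conj} with $Wv$. The term $\langle\p_xWv,\la Wv\rangle$ vanishes, so only the drift and the viscosity need attention.

Let $E=W-W_0$. The operator $\la E$ is bounded, and so is $E\,i\p_y=\la E-W\CB_q$. Hence $W(dv_y)=-i\la W_0(dv)+O(\|v\|)$ in $L^2$. Moving $\la$ onto $E$ in the cross term, we obtain
\[
\langle W(dv_y),Wv\rangle=2\pi\langle(dv)_y,v\rangle+O(\|v\|^2)=O(\|v\|^2),
\]
because $d$ is real.

Integration by parts in $x$ gives $\langle Wv_{xx},Wv\rangle\le-\|Wv_x\|^2+C\|v_x\|\|v\|$. With $p=iv_y$ we have $v_{yy}=-\CR_qp+\CB_qp$ and $\CR_qv=p+\CB_qv$. Using Proposition \ref{P:W}(2) twice,
\[
\langle Wv_{yy},Wv\rangle=-\langle Wp,W(p+\CB_qv)\rangle+\langle W\CB_qp,Wv\rangle\le-\|Wp\|^2+C\|v_y\|\|v\|.
\]
By Proposition \ref{P:W}(3), $\langle W\Delta v,Wv\rangle\le-c\|\nabla v\|^2+C\|v\|^2$. This proves \eqref{energy}.
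\end{proof}

\subsection{Existence of solutions}\label{SS:exist}
The map $u\mapsto\bar u(-t)$ preserves \eqref{DS}, and $a(\la;\bar q)=\overline{a(-\bar\la;q)}$. So we consider only $t\ge0$.

Take $u_0^\ep\in C_c^\infty$ tending to $u_0$ in $\Sigma^s$ as $\ep\to0$. Let $u=u^\ep$ be the maximal solution of
\[
u_t=iu_{xy}+iV(u)u+\ep\Delta u,\qquad u(0)=u_0^\ep,
\]
given by Lemma \ref{L:parabolic} with $r_0=4$. The hypotheses of that lemma follow from \eqref{top}. For $r\ge4$ define
\[
\CG_r(u)=\big(W_u\p_x^ru,\ \widetilde W_u\p_y^ru,\ \jz^ru\big)\in(L^2)^3,
\]
where $\widetilde W$ is the mirror image of $W$. Fix $\eta\in(0,1]$, depending only on $R_0$ and $\delta_0$, such that $\|u-u_0\|_{\Sigma^2}\le\eta$ implies $\delta(u)\ge\delta_0/2$. For such $u$, Proposition \ref{P:W} and \eqref{trace} give
\begin{equation}\label{equiv}
K_0^{-1}\|u\|_{\Sigma^r}\le\|\CG_r(u)\|\le K_0\|u\|_{\Sigma^r},\qquad K_0=K_0(R_0,\delta_0)\ge1.
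\end{equation}

Put $R=4K_0^2(R_0+1)$. For small $\ep$, consider the largest time interval starting at $0$ on which
\begin{equation}\label{boot}
\|u-u_0\|_{\Sigma^2}\le\eta,\qquad\|u\|_{\Sigma^4}\le R.
\end{equation}
There $\|u_t\|_{\Sigma^2}\le C(R)$, so \eqref{coef} holds with $q=u$ and $d=0$. Apply \eqref{energy} to $v=\p_x^ru$ with $f=f_r(u)$, and to its mirror image. Since $V$ is real, we also have
\[
\frac d{dt}\|\jz^ru\|^2\le C\|\jz^{r-1}\nabla u\|\,\|\jz^ru\|.
\]
Altogether,
\begin{equation}\label{Gronwall}
\frac d{dt}\|\CG_r(u)\|^2\le C(r,R,\delta_0)\big(1+\|u\|_{H^{r-1}}^2\big)\|\CG_r(u)\|^2.
\end{equation}

Take $r=4$. By \eqref{equiv}, \eqref{Gronwall} and the bound on $u_t$, there is $T=T(R_0,\delta_0)$ such that both inequalities in \eqref{boot} improve by a factor $\frac12$ for $t\le T$ and small $\ep$. Hence $u^\ep$ exists and satisfies \eqref{boot} on $[0,T]$. Induction on $r$ in \eqref{Gronwall} bounds $u^\ep$ in $L^\infty([0,T];\Sigma^s)$ in terms of $\|u_0\|_{\Sigma^s}$, $R_0$ and $\delta_0$. By the Arzel\`a--Ascoli theorem a subsequence converges in $C([0,T];\Sigma^{s-1})$. The limit $u\in L^\infty([0,T];\Sigma^s)$ solves \eqref{DS}, has $u(0)=u_0$, and satisfies $\delta(u(t))\ge\delta_0/2$.

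\subsection{Uniqueness and dependence on the data}
Let $u\in L^\infty([0,T];\Sigma^s)$ be any solution, and $v=\p_x^su$. We first check that \eqref{conj} still holds with $q=u$.

Let $J_n$ be a standard mollifier in $x$. Since $\CB_u$ is Lipschitz in $x$ with values in the operators on $L^2_y$, Friedrichs' lemma gives $\p_x[J_n,\CB_u]v\to0$ in $L^2$, for each $t$ and boundedly in $t$. Next mollify $J_nv$ in $y$. This commutes with $\p_x\p_y$, and $\p_x\CB_u$ is bounded from $H^1_xL^2_y$ to $L^2$. We obtain functions $v_n$ to which \eqref{conj} applies, with $v_n(t)\to v(t)$ in $L^2$ for every $t$ and
\[
\p_tv_n-\p_x(\CR_uv_n)\to f_s(u)\quad\text{in }L^2([0,T];L^2).
\]
Passing to the limit in Duhamel's formula, $g=W_uv$ is the mild solution of
\[
g_t-\la g_x=DW_u[u_t]v-\la\,DW_u[u_x]v+W_u\big((\p_x\CB_u)v+f_s(u)\big).
\]
Here $DW$ is the derivative of $q\mapsto W_q$, and $u_t$ stands for $iu_{xy}+iV(u)u$. The weighted function $p=\jz^su$ solves
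\[
p_t-ip_{xy}=i[\jz^s,\p_x\p_y]u+iV(u)p.
\]
Therefore
\begin{equation}\label{Duhamel}
\CG_s(u(t))=S(t)\CG_s(u(0))+\int_0^tS(t-t')\CH(u(t'))\,dt'.
\end{equation}
The group $S(t)=(e^{t\la\p_x},e^{t\la\p_y},e^{it\p_x\p_y})$ is unitary and does not depend on $u$. By Lemma \ref{L:top}, Proposition \ref{P:W}(1) and \eqref{trace}, the maps $\CG_s$ and $\CH$ are Lipschitz from bounded subsets of $\Sigma^s$ to $(L^2)^3$.

Let $u,\tilde u$ lie in a bounded subset of $\Sigma^s$, with $\delta(u)\ge\delta_0/2$. We have
\[
W_u\p_x^s(u-\tilde u)=\big(W_u\p_x^su-W_{\tilde u}\p_x^s\tilde u\big)+(W_{\tilde u}-W_u)\p_x^s\tilde u.
\]
So Proposition \ref{P:W} bounds $\|u-\tilde u\|_{\Sigma^s}$ by $C\|\CG_s(u)-\CG_s(\tilde u)\|+C\|u-\tilde u\|_{\Sigma^2}$. Interpolate the last term between $\Sigma^s$ and $L^2$. The $L^2$ norm is controlled by the third component of $\CG_s$, hence
\begin{equation}\label{biLip}
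\|u-\tilde u\|_{\Sigma^s}\le C\|\CG_s(u)-\CG_s(\tilde u)\|.
\end{equation}

Take for $u$ the solution of Subsection \ref{SS:exist}. By \eqref{Duhamel} and \eqref{biLip} it is continuous in $\Sigma^s$. If $\tilde u$ is any solution in $L^\infty([0,T];\Sigma^s)$, the same two formulas and Gronwall's inequality give
\[
\sup_{[0,T]}\|u-\tilde u\|_{\Sigma^s}\le C\|u(0)-\tilde u(0)\|_{\Sigma^s}.
\]
This proves Main Theorem \ref{M1}.

\section{Nonexistence for unstable data}\label{S:NE}

In this section $\sigma=1$ and $s\ge4$. Let $\mathcal U\subset\Sigma^s$ be the set of data having a slice $q$ such that $a(\cdot\,;q)$ has a zero with $\Im\la>0$. We call these data \emph{unstable}.

\begin{mainthm}\label{M2}
\begin{enumerate}
\item The set $\mathcal U$ is open, and its closure is the complement of the set of stable data.
\item There is a dense $G_\delta$ subset of $\mathcal U$ whose elements have no $H^s$ solution on $[0,T]$ for any $T>0$.
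\item For every $\ep>0$ this subset contains a compactly supported $u_0$ with $\|u_0\|_{H^s}<\ep$ and $\mathcal L(u_0)<\frac\pi2+\ep$.
\end{enumerate}
\end{mainthm}

No weighted bound is assumed on the solutions in (2).

\subsection{The unstable set}
Openness follows from Lemma \ref{L:Jost} and Rouch\'e's theorem. The stable set is open and disjoint from $\mathcal U$. It remains to approximate by unstable data a function $u_0$ with a slice $q=u_0(x_0,\cdot)$ such that $a(\la_0;q)=0$ for a real $\la_0$.

Let $\tilde\psi$ be the Jost solution for $q+v$. Integrating the derivative of $\varphi_1\tilde\psi_2-\varphi_2\tilde\psi_1$ over $\R$ gives
\[
a(\la;q+v)-a(\la;q)=\int\big(\varphi_2\tilde\psi_2v+\varphi_1\tilde\psi_1\bar v\big)\,dy.
\]
At $\la_0$ we have $\varphi=c\psi$ with $c\ne0$. So the derivative of $a(\la_0;\cdot)$ at $q$ is $v\mapsto c\int(\psi_2^2v+\psi_1^2\bar v)$. Let $w=e^{-i\la_0y}w_0(y-L)$, where $w_0\in C_c^\infty$ and $\int w_0=1$. As $L\to\infty$ the derivative of $\C\ni\zeta\mapsto a(\la_0;q+\zeta w)$ at $0$ tends to $\zeta\mapsto c\zeta$. Fix $L$ for which it is invertible.

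The implicit function theorem, with the continuous parameter $\kappa\geq0$, gives $\zeta(\kappa)\to0$ as $\kappa\to0$ such that $a(\la_0+i\kappa;q+\zeta(\kappa)w)=0$. If $\omega\in C_c^\infty$ and $\omega(x_0)=1$, then $u_0+\zeta(\kappa)\omega(x)w(y)\in\mathcal U$ for small $\kappa>0$. This proves (1).

\subsection{A necessary condition for existence}
For an integer $R\ge1$, let $E_R$ be the closure in $H^s$ of the set of data which have an $H^s$ solution on $[0,1/R]$ bounded by $R$ in $H^s$.

Let $u_0\in\mathcal U$. By symmetry we may assume that $q=u_0(x_0,\cdot)$ satisfies $a(\la_0;q)=0$ with $\kappa=\Im\la_0>0$. Then $\psi$ is a multiple of $\varphi$, so it decays exponentially at both ends, and $\psi_j^2\in H^1(\R)$. The functional $\ell(v)=\int(\psi_2^2v+\psi_1^2\bar v)$ is thus bounded on $H^{-1}(\R)$. By Lemma \ref{L:adjoint},
\begin{equation}\label{eigen}
\ell(\CR_qv)=\la_0\ell(v),\qquad v\in L^2(\R).
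\end{equation}
Fix a real $\theta\in C_c^\infty((1,2))$ with $\|\theta\|=1$. For $N\ge1$ put
\[
\Theta_N(x)=N^{1/4}\theta\big(N^{1/2}(x-x_0)\big)e^{iNx},\qquad L_N(v)=\int\Theta_N(x)\,\ell\big(v(x,\cdot)\big)\,dx.
\]
Then $|L_N(v)|\le C\|v\|$. The functionals $L_N$ depend on $u_0$ only through $x_0$, $q$ and $\la_0$.

\begin{prop}\label{P:necessary}
If $u_0\in E_R$, then $\sup_{N\ge1}N^{1/2}|L_N(\p_x^su_0)|<\infty$.
\end{prop}

\begin{proof}
Let $u$ be an $H^s$ solution on $[0,1/R]$ bounded by $R$. Put $\eta=\|u(0)-u_0\|_{H^s}$, $v=\p_x^su$ and $g(t)=L_N(v(t))$. The constants below do not depend on $N$ or $u$. By \eqref{veq}, $g$ is Lipschitz and
\[
g'=-\int\Theta_N'\,\ell(\CR_uv)\,dx+O(1).
\]
Both $u_t$ and $u_x$ are bounded in $H^1$. So by \eqref{trace}, for $x$ in the support of $\Theta_N$,
\[
\|u(t,x,\cdot)-q\|_{L^2_y}\le C(\eta+t+N^{-1/2}).
\]
The operator $\CR_u-\CR_q=\CB_u-\CB_q$ obeys the same bound. Moreover $\|\Theta_N'-iN\Theta_N\|\le CN^{1/2}$. Using \eqref{eigen} we obtain
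\[
|g'+iN\la_0g|\le C(N^{1/2}+Nt+N\eta).
\]
Multiply by $e^{iN\la_0t}$, whose modulus is $e^{-\kappa Nt}$, and integrate over $[0,1/R]$:
\[
|g(0)|\le Ce^{-\kappa N/R}+C\int_0^\infty e^{-\kappa Nt}(N^{1/2}+Nt+N\eta)\,dt\le C(N^{-1/2}+\eta).
\]
Since $u_0\in E_R$, we may let $\eta\to0$ with $N$ fixed.
\end{proof}

\subsection{Data which violate the condition}
Choose $w\in C_c^\infty(\R)$ with $\int\psi_2^2w=1$. With $N_j=4^j$ put
\[
p(x,y)=\sum_{j\ge1}jN_j^{-1/2}(-iN_j)^{-s}\,\overline{\Theta_{N_j}(x)}\,w(y).
\]
The series converges absolutely in $H^s$. Its sum has compact support, and $p(x_0,\cdot)=0$. The functions $\Theta_{N_j}$ have disjoint supports, and
\[
\|(-iN)^{-s}\p_x^s\overline{\Theta_N}-\overline{\Theta_N}\|+\Big|\int\Theta_N^2\,dx\Big|\le CN^{-1/2}.
\]
It follows that $N_j^{1/2}L_{N_j}(\p_x^sp)=j(1+o(1))$, which is unbounded.

The data $u_0+\tau p$, $\tau\in\R$, all have the slice $q$ at $x_0$. So they lie in $\mathcal U$ and share the functionals $L_N$. By Proposition \ref{P:necessary}, at most one of them belongs to $\bigcup_RE_R$. Hence the $G_\delta$ set $\mathcal U\setminus\bigcup_RE_R$ is dense in $\mathcal U$. Every datum with a local $H^s$ solution lies in some $E_R$, so (2) follows.

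For (3), take $0\le q\in C_c^\infty$ with $\frac\pi2<\int q<\frac\pi2+\min(\ep,1)$, and $\omega\in C_c^\infty$ with $0\le\omega\le1=\omega(0)$. By Lemma \ref{L:zeros}(3), $u_0=\omega(x)\,\eta q(\eta y)$ is unstable for every $\eta>0$. For small $\eta$ it has $\mathcal L(u_0)=\int q$ and $\|u_0\|_{H^s}=O(\eta^{1/2})$. Now add $\tau p$ with a suitable small $\tau$. This proves Main Theorem \ref{M2}.

\section{The spin-field system}\label{S:spin}

The system of \cite{Martina,LNZ} is
\[
u_t=u\wedge_\pm\square u+u_Y\phi_X-u_X\phi_Y,\qquad\square\phi=-2\langle u,u_X\wedge_\pm u_Y\rangle_\pm,
\]
where $u$ takes values in $\mathbb S^2$ (upper sign) or $\mathbb H^2$ (lower sign), and the products are those of the metric $\operatorname{diag}(\pm1,1,1)$. Let $w$ be a stereographic coordinate, centered at the value of $u$ at infinity, in which $u\wedge_\pm$ is multiplication by $i$. It covers $\mathbb S^2$ minus one point, or all of $\mathbb H^2=\{|w|<1\}$. The metric is $h|dw|^2$, and its Christoffel symbol is $\Gamma$, where
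\[
h=\frac4{(1\pm|w|^2)^2},\qquad\Gamma=\p_w\log h=\mp\frac{2\bar w}{1\pm|w|^2}.
\]
In characteristic coordinates, and with the same radiation condition as before, the system reads
\begin{equation}\label{spin}
\left\{\begin{aligned}
&w_t=iw_{xy}+\CN(w),\qquad\CN(w)=i\Gamma w_xw_y+\tfrac12(\phi_yw_x-\phi_xw_y),\\
&\phi=\p_x^{-1}\p_y^{-1}F,\qquad F=h\Im(\bar w_xw_y).
\end{aligned}\right.
\end{equation}
It is invariant under the exchange of $x$ and $y$. For $\mathbb H^2$, all data and solutions are understood to satisfy $\sup|w|<1$, and constants also depend on a lower bound for $1-\sup|w|$.

\begin{mainthm}\label{M3}
Let $s\ge6$ be an integer and $w_0\in\Sigma^s$. There are $T>0$, depending only on a bound for $\|w_0\|_{\Sigma^6}$, and a unique solution $w\in L^\infty([0,T];\Sigma^s)\cap C([0,T];\Sigma^{s-1})$ of \eqref{spin} with $w(0)=w_0$. On bounded subsets of $\Sigma^s$ the flow is Lipschitz for the $H^1$ norm.
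\end{mainthm}

\subsection{Reduction to the linear equation}
Let $r\ge5$ and $Z=\p_x^rw$. The Leibniz rule gives, for smooth solutions,
\begin{equation}\label{Z}
\begin{aligned}
Z_t={}&iZ_{xy}+(i\Gamma w_y+\tfrac12\phi_y)Z_x+(i\Gamma w_x-\tfrac12\phi_x)Z_y\\
&-\tfrac12w_y\,\p_y^{-1}\big(h\Im(\bar Z_xw_y)\big)+f,
\end{aligned}
\end{equation}
with
\begin{equation}\label{fbound}
\|f\|\le C\big(\|w\|_{H^{\lfloor r/2\rfloor+3}}\big)\|w\|_{H^r}.
\end{equation}
Indeed, the only other term with $r+1$ derivatives on one factor is a multiple of $w_y\p_y^{-1}(h\Im(\bar w_xZ_y))$, and we integrate it by parts in $y$. Then $f$ consists of local products, and of terms $\p^\alpha w\;\p_y^{-1}(\cdots)$ with at least two factors of derivatives of $w$ or $\bar w$ inside. The coefficients are smooth functions of $w$. Each term has $r+2$ derivatives in all and at most $r$ on any factor. So every factor but the highest has order at most $\lfloor r/2\rfloor+1$. We put the highest factor in $L^2$, and the others in $L^\infty$ or $L^\infty_xL^2_y$ as in Lemma \ref{L:top}. This gives \eqref{fbound}. The same expansion shows that $\CN$ satisfies the hypotheses of Lemma \ref{L:parabolic} with $r_0=6$.

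We remove the local term in $Z_x$ by a change of gauge. Set
\[
\Lambda=\log2+\p_y^{-1}(\Gamma w_y)-\tfrac i2\phi,\qquad v=e^\Lambda Z,
\]
\[
q=-\tfrac i{\sqrt8}e^\Lambda w_y,\qquad d=i(\Gamma w_x-\Lambda_x)-\tfrac12\phi_x.
\]
Since $2\Re(\Gamma w_y)=\p_y\log h$, we have $|e^\Lambda|^2=h$. Hence $\Re\Lambda_x=\Re(\Gamma w_x)$, and $d$ is real.

Suppose $\|w\|_{\Sigma^6}\le R$. By \eqref{trace}, $\phi$ is bounded together with its spatial derivatives up to order $4$, and so $\|w_t\|_{\Sigma^3}\le C(R)$. Using \eqref{trace} again, $\Lambda_t$ and the spatial derivatives of $\Lambda$ up to order $2$ are bounded, and \eqref{coef} holds with $K=C(R)$. Finally, taking $\sigma=-1$ in \eqref{R},
\[
\CB_q(e^\Lambda Z_x)=-\tfrac12e^\Lambda w_y\,\p_y^{-1}\big(h\Im(\bar Z_xw_y)\big).
\]
Therefore \eqref{Z} becomes
\begin{equation}\label{vspin}
v_t=\p_x(\CR_qv)+d\,v_y+\tilde f,\qquad\|\tilde f\|\le C(R)\big(\|f\|+\|Z\|\big).
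\end{equation}
The sign is $\sigma=-1$ \emph{for both targets}. By Lemma \ref{L:zeros}(1), Lemma \ref{L:linear} applies with $\delta=1$, whatever the size of $w$.

\subsection{Existence of solutions}
Add $\ep\Delta w$ to \eqref{spin} and approximate $w_0$ in $\Sigma^s$ by $C_c^\infty$ data. The bounds on $\Lambda$, $q$ and $d$ are unchanged. Equation \eqref{vspin} acquires the term $\ep\Delta v$ and an error of norm at most $C\ep(\|\nabla v\|+\|v\|)$, which \eqref{energy} absorbs. The vector field $(\phi_y,-\phi_x)$ is bounded and divergence free, and $|\Gamma|\le C|w|$. Integration by parts thus gives $\frac d{dt}\|\jz^rw\|^2\le C(R)\|w\|_{\Sigma^r}^2$.

Let $\mathcal E_r$ be the sum of $\|W_qv\|^2$, its mirror image, and $\|\jz^rw\|^2$. By Proposition \ref{P:W}, $\mathcal E_r$ is comparable to $\|w\|_{\Sigma^r}^2$, with constants depending only on a bound for $\|w\|_{\Sigma^3}$. As long as $\|w\|_{\Sigma^6}\le R$, we have shown that
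\[
\frac d{dt}\mathcal E_r\le C\big(R,\|w\|_{H^{\lfloor r/2\rfloor+3}}\big)\mathcal E_r,\qquad\|w_t\|_{\Sigma^3}\le C(R).
\]
The argument of Subsection \ref{SS:exist} now applies with $\Sigma^3$ and $\Sigma^6$ in place of $\Sigma^2$ and $\Sigma^4$. For $\mathbb H^2$, choose $\eta$ in \eqref{boot} so that $\sup|w|$ stays away from $1$. The case $r=6$ gives a time $T$ independent of $\ep$. The cases $r\ge7$ follow by induction, because then $\lfloor r/2\rfloor+3<r$. A subsequence converges in $C([0,T];\Sigma^{s-1})$ to a solution bounded in $\Sigma^s$.

\subsection{Uniqueness}
Let $w,\tilde w$ be solutions bounded in $\Sigma^6$, and $\zeta=w-\tilde w$. By the Cauchy--Schwarz inequality and \eqref{trace},
\[
\|\phi_x-\tilde\phi_x\|_{L^2_xL^\infty_y}+\|\phi_y-\tilde\phi_y\|_{L^2_yL^\infty_x}\le C\|\zeta\|_{H^1}.
\]
Hence $\|\CN(w)-\CN(\tilde w)\|\le C\|\zeta\|_{H^1}$ and $\frac d{dt}\|\zeta\|^2\le C\|\zeta\|_{H^1}^2$.

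Subtract the two equations, differentiate in $x$, and write $\tilde w=w-\zeta$. The terms which are linear in $\zeta$ and contain its second derivatives are those displayed in \eqref{Z} with $Z=\zeta_x$, together with the one that we integrated by parts. Every other term contains a factor controlled by $|\zeta|+|\nabla\zeta|$, or one of the two field differences above. Its remaining factors are bounded in $L^\infty$ and, where needed, in the mixed norms of \eqref{trace}. Thus $Z=\zeta_x$ satisfies \eqref{Z} with $\|f\|\le C\|\zeta\|_{H^1}$.

Apply \eqref{vspin} and \eqref{energy} to $\zeta_x$, and their mirror images to $\zeta_y$. Proposition \ref{P:W}(3) and Gronwall's inequality give $\|\zeta(t)\|_{H^1}\le C\|\zeta(0)\|_{H^1}$ on $[0,T]$. This proves Main Theorem \ref{M3}.

\section{Appendix: the parabolic approximation}

For the target $\mathbb H^2$, boundedness below includes that $\sup|w|$ stays away from $1$.

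\begin{lemma}\label{L:parabolic}
Let $r_0\geq2$. Suppose that, for every integer $r\ge r_0$, the map $\CN$ is Lipschitz from bounded subsets of $H^r$ to $H^{r-1}$, and that
\[
\|\CN(w)\|_{H^r}\le C(\|w\|_{H^r})\|w\|_{H^{r+1}},\qquad|\CN(w)|\le C(\|w\|_{H^{r_0}})(|w|+|\nabla w|).
\]
Then for $\ep>0$ and data in $C_c^\infty$, the equation $w_t=iw_{xy}+\ep\Delta w+\CN(w)$ has a local solution which is $C^1$ in time with values in every $\Sigma^r$. It can be continued as long as it stays bounded in $H^{r_0}$.
\end{lemma}

\begin{proof}
The semigroup $e^{t(i\p_x\p_y+\ep\Delta)}$ maps $H^{r-1}$ to $H^r$ with norm $O(1+(\ep t)^{-1/2})$. The contraction principle gives a maximal solution in each $H^r$, $r\ge r_0$. The first bound on $\CN$ is linear in the highest norm. So the singular Gronwall inequality shows, by induction on $r$, that the lifespan does not depend on $r$.

Let $\omega=\min(\jz,n)^r$, so that $|\nabla\omega|\le r\omega$. On a compact interval of existence the second bound gives
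\[
\frac d{dt}\|\omega w\|^2\le-2\ep\|\omega\nabla w\|^2+C\|\omega w\|\big(\|\omega w\|+\|\omega\nabla w\|\big)\le C_\ep\|\omega w\|^2.
\]
Let $n\to\infty$. All weighted $L^2$ norms are then locally bounded in time, and interpolation and the equation give the stated regularity.
\end{proof}

\end{document}
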